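\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,geometry}

\newcommand{\C}{\mathbf{C}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Gr}{Gr}

\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}

\title{Foliations of projective space invariant under endomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 32H50, Secondary: 37F75, 37F80}

\begin{document}

\begin{abstract}
  We determine, in every dimension and codimension, the foliations and
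  fibrations of complex projective space that are preserved by a
  noninvertible endomorphism, along with the endomorphisms preserving them.
  We also show that an invariant holomorphic distribution is
  automatically integrable, and that it is algebraic even when it is
  given only near one point of the support of the equilibrium measure.
\end{abstract}

\maketitle

\section*{Introduction}
The purpose of this paper is to classify the foliations of $\P^k$
that are preserved by a holomorphic map $f:\P^k\to\P^k$ of
algebraic degree $d\ge2$. The dimension $k$ and the dimension of the
leaves are arbitrary.

By a \emph{distribution} of rank $q$ we mean a field $\cD$ of
$q$-dimensional subspaces $\cD_x\subset T_x\P^k$ depending rationally
on $x$. A \emph{foliation} is an integrable distribution.
We call $\cD$ \emph{invariant} if $Df(\cD_x)=\cD_{f(x)}$ for general $x$,
and \emph{periodic} if it is invariant under an iterate of $f$.
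It is \emph{toric} in the homogeneous coordinates $[z_0:\dots:z_k]$
if it is the common kernel of a family of forms
\begin{equation*}
  \lambda_0\frac{dz_0}{z_0}+\dots+\lambda_k\frac{dz_k}{z_k},
  \qquad \lambda_i\in\C,\quad\sum\lambda_i=0.
\end{equation*}
Every toric distribution is invariant under $[z_0^d:\dots:z_k^d]$.
No other distributions occur.

\begin{thmA}
  For every $f$ there is one system of homogeneous coordinates
  in which all periodic distributions are toric.
  In particular, they are all integrable.
\end{thmA}

The maps preserving a given toric distribution are listed in
Proposition~\ref{p:maps}. For foliations with algebraic leaves,
the theorem takes the following form.

\begin{thmB}
  Let $\pi:\P^k\dashrightarrow Y$ be a dominant rational map with
  irreducible general fibers, and suppose $\pi\circ f^n=g\circ\pi$
  for some $n\ge1$ and some rational selfmap $g$ of $Y$.
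  Then the field $\pi^*\C(Y)$ is generated by Laurent monomials in the
  coordinates of Theorem~A. In particular, $Y$ is rational and the
  general fibers are orbit closures of a torus.
\end{thmB}

Distributions that arise in dynamics are often defined only locally.
Let $J$ be the support of the equilibrium measure of $f$.

\begin{thmC}
  Let $\cD$ be a holomorphic, possibly singular, distribution on a
  connected open set $U\subset\P^k$ that meets $J$.
  Suppose that $(f^n)^*\cD=\cD$ near $x$ whenever $x\in U\cap J$ and
  $f^n(x)\in U$. Then $\cD$ extends to an invariant distribution
  on $\P^k$, and hence is toric.
\end{thmC}

For $k=2$, the invariant pencils were classified by Dabija and
Jonsson~\cite{DJ1} and the invariant foliations by Favre and
Pereira~\cite{FP1}. Invariant webs on the plane were treated
in~\cite{DJ2,FP2}. We know of no earlier classification of invariant
foliations for $k\ge3$. Lo Bianco, Pereira, Rousseau and
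Touzet~\cite{LPRT} studied the transverse action of rational maps
preserving a foliation of codimension one. Dupont and Taflin~\cite{DT}
studied endomorphisms of $\P^k$ preserving a fibration, under a hypothesis
to which they knew no exception; we give one in Section~\ref{sec:skew}.
On $\P^2$, Tapiero~\cite{Ta} constructed invariant foliations near the
Julia set minus the exceptional set, for maps with a certain product
structure. To extend them to the plane he assumed that they extend across
the exceptional set. Theorem~C makes this assumption unnecessary.

In rank one, a degree bound follows from the method of Dabija and Jonsson in~\cite{DJ2}.
They observe that an invariant web is also preserved under taking
preimages, split the ramification divisor into a part made of leaves and a
sectional part, and bound the web by comparing degrees. For a distribution,
this count controls only the first Chern class. We show that invariance
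under preimages also bounds the degrees of all generators and syzygies of
the module of tangent vector fields. The bound leaves no room for any
relation among the generators.

The tool for this step is the trace of differential forms, which Kawakami
and Totaro~\cite{KT} used to deduce Bott vanishing from the existence of an
endomorphism. We apply it to local cohomology, as Hochster and
Roberts~\cite{HR} did with the Frobenius map. Related techniques appear in
the recent proofs that totally invariant subvarieties of $\P^k$ are
linear~\cite{LM,MY}; we do not use that theorem. The proof of Theorem~C
relies on the inverse branches of Briend and Duval~\cite{BD1,BD2}.
For local-to-global results of a similar flavor in one variable,
see~\cite{DFG,JX}.

Sections~\ref{sec:dist} and~\ref{sec:selfmaps} contain preliminaries, and
the degree bound is obtained in Section~\ref{sec:invariance}.
The maps are described in Section~\ref{sec:examples}.
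We prove Theorems~A and~B in Section~\ref{sec:proof} and Theorem~C in
Section~\ref{sec:local}.

\section{Distributions and graded modules}\label{sec:dist}
Write $V=\C^{k+1}$, $S=\C[z_0,\dots,z_k]$ and $\fm=(z_0,\dots,z_k)$.
We identify a polynomial vector field $X\in S\otimes V$ with the $k$-form
$\iota_X(dz_0\wedge\dots\wedge dz_k)$. The module $\Omega$ of polynomial
$k$-forms is graded by $\deg z_i=\deg dz_i=1$. Thus constant vector
fields have degree $k$, and linear vector fields have degree $k+1$.

A distribution $\cD$ of rank $q$ on $\P^k$ lifts to a distribution of rank
$q+1$ on $V$, containing the radial direction and invariant under
homotheties. Let $M\subset\Omega$ be the module of polynomial vector fields
tangent to the lift at a general point. It is graded, it has rank $q+1$,
and the quotient $Q=\Omega/M$ is torsion free.

If $N$ is a finitely generated graded $S$-module, its local cohomology
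$H^i_\fm(N)$ vanishes in large degrees. Moreover, $H^i_\fm(N)_j$ is dual to
$\Ext^{k+1-i}(N,S)_{-j-k-1}$; see~\cite[\S3.6]{BH}.
We need the following standard consequence.

\begin{lem}\label{l:betti}
  Suppose $H^i_\fm(N)_j=0$ for all $i$ and all $j>0$. Then every term of
  the minimal free resolution $P_\bullet$ of $N$ is generated in
  degrees at most $k+1$.
\end{lem}
\begin{proof}
  Let $e$ be the largest degree of a basis element of any term, and let
  $p$ be the largest index for which $P_p$ has a basis element of this
  degree. The dual basis element $\xi\in\Hom(P_p,S)$ has degree $-e$.
  It is a cocycle, because $\Hom(P_{p+1},S)$ vanishes in degree $-e$.
  It is not a coboundary, because the resolution is minimal.
  Hence $\Ext^p(N,S)_{-e}\ne0$, and duality gives $e-k-1\le0$.
\end{proof}

\section{Selfmaps of the cone and of projective space}\label{sec:selfmaps}
The map $f$ lifts to a homogeneous polynomial map $F:V\to V$ of degree $d$
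with $F^{-1}(0)=\{0\}$. Such a map is finite, flat and surjective, and
$\|F(z)\|\asymp\|z\|^d$.

The \emph{trace} of $\eta\in\Omega$ is defined away from the critical
values by $F_*\eta=\sum_g g^*\eta$, where $g$ runs over the $d^{k+1}$ local
inverses of $F$. The trace of a holomorphic form under a finite map of
manifolds extends holomorphically~\cite{Gr}, and homogeneity shows that
$F_*\eta\in\Omega$. For $s\in S$ we have
\begin{equation}\label{e:trace}
  F_*F^*\eta=d^{k+1}\eta
  \quad\text{and}\quad
  F_*((s\circ F)\eta)=s\,F_*\eta.
\end{equation}

Next we consider linear vector fields that can be pushed forward.

\begin{lem}\label{l:diag}
  Let $\Phi$ be a homogeneous polynomial selfmap of a vector space $W$,
  of degree $e\ge\dim W$, with $\Phi^{-1}(0)=\{0\}$. Then the maps
  $X\in\End W$ such that $D\Phi\cdot X=Y\circ\Phi$ for some $Y\in\End W$
  are simultaneously diagonalizable.
\end{lem}
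\begin{proof}
  The relation says that $(X,Y)$ annihilates
  $\Phi\in\Sym^eW^*\otimes W$. So these $X$ form a Lie algebra, and the
  nilpotent parts $X'$, $Y'$ of $X$, $Y$ satisfy the same relation.
  Integrating it gives $\Phi(\exp(tX')z)=\exp(tY')\Phi(z)$.
  As $\Phi$ is surjective and $\|\Phi(z)\|\asymp\|z\|^e$, we get
  \begin{equation*}
    \|\exp(tY')\|\asymp\|\exp(tX')\|^e,\qquad t\in\C.
  \end{equation*}
  The left side is $O(|t|^{\dim W-1})$ as $t\to\infty$. If $X'\ne0$, the
  right side grows at least like $|t|^e$. Hence $X'=0$.
  Finally, a Lie algebra of diagonalizable matrices is
  abelian~\cite[\S8.1]{Hu}.
\end{proof}

The remaining facts are used only for Theorem~C; a general reference
is~\cite{DS}. The functions $d^{-n}\log\|F^n\|$ are locally uniformly
bounded on $V\setminus\{0\}$. The equilibrium measure $\mu$ is mixing and
gives no mass to proper analytic subsets of a connected open set.
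Its Lyapunov exponents are positive~\cite{BD1}, and its support satisfies
$f^{-1}(J)=J$. We call a point \emph{typical} if it is not a critical value
of any iterate and its preimages under $f^n$ equidistribute to $\mu$.
Lebesgue almost every point is typical.

Given $\varepsilon>0$, call a set $E$ \emph{$\varepsilon$-good} if, for
large $n$, the map $f^n$ has at least $(1-\varepsilon)d^{kn}$ holomorphic
inverse branches on $E$ whose images have diameter at most $\delta_n$,
where $\delta_n\to0$. We shall use two kinds of such sets.
\begin{itemize}
\item[(a)]
  For every $\varepsilon>0$, $\mu$-almost every point is the center of an
  $\varepsilon$-good ball; see~\cite{BD1} and~\cite[\S1.4]{DS}.
\item[(b)]
  Let $\ell$ be a line not contained in the critical values of any iterate.
  For every $\varepsilon>0$ there is a finite set $Z\subset\ell$ such that
  every compact topological disc in $\ell\setminus Z$ is
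  $\varepsilon$-good; see~\cite{BD2}.
\end{itemize}

\section{Invariant distributions}\label{sec:invariance}
Let $\cD$ be an invariant distribution. Since $Df$ is generically
invertible, $\cD$ is also preserved by all local inverses of $f$.

Let us first see what the degree count of~\cite{DJ2} gives.
View $\cD$ as a saturated subsheaf of the tangent sheaf, with determinant
$\cO(c)$. The sectional part of the ramification divisor is the zero
divisor of $\det\cD\to f^*\det\cD$. It has degree $(d-1)c$, so $c\ge0$.
In rank one this means that $\cD$ is given by a constant or a linear vector
field. In higher rank the inequality is too weak: for instance, the
contact distribution on $\P^3$ has $c=2$. The next result replaces it.

\begin{prop}\label{p:free}
  If $\cD$ is invariant, then $M$ is a free $S$-module, with a basis
  consisting of constant and linear vector fields.
\end{prop}
\begin{proof}
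  If $g$ is a local biholomorphism of $V$, then the pullback of the form
  attached to a vector field $X$ is the form attached to
  $(\det Dg)\,g^*X$. The lift of $\cD$ is preserved by $F$ and by its local
  inverses. Therefore both $F^*$ and $F_*$ preserve $M$, and so they act
  on $Q=\Omega/M$.

  Let $Q'$ be $Q$, with $s\in S$ acting as multiplication by $s\circ F$.
  By~\eqref{e:trace}, the $S$-linear map $F^*:Q\to Q'$ has an $S$-linear
  left inverse. It thus induces injections $H^i_\fm(Q)\to H^i_\fm(Q')$.
  The components of $F$ generate an ideal with radical $\fm$, so
  $H^i_\fm(Q')=H^i_\fm(Q)$. Since $F^*$ multiplies degrees by $d$, we obtain
  injections
  \begin{equation*}
    H^i_\fm(Q)_j\hookrightarrow H^i_\fm(Q)_{dj}
    \hookrightarrow H^i_\fm(Q)_{d^2j}\hookrightarrow\cdots.
  \end{equation*}
  Hence $H^i_\fm(Q)_j=0$ for $j>0$, and Lemma~\ref{l:betti} applies to the
  minimal free resolution $P_\bullet$ of $Q$.

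  Let $K\subset V$ be the space of constant vector fields in $M$.
  The module $Q$ is generated in degree $k$, and $P_0=S\otimes(V/K)$.
  By minimality, the generators of $P_p$ have degree at least $k+p$.
  So $P_1$ is generated in degree $k+1$ and $P_2=0$.
  In other words, $M/(S\otimes K)\simeq P_1$ is free on linear vector
  fields.
\end{proof}

\section{Examples}\label{sec:examples}
Here we describe the maps that preserve a toric distribution, and spell
out some special cases.

\subsection{Toric distributions}
Let $\cD$ be toric, of rank less than $k$. Denote by $x=(x_0,\dots,x_m)$
the coordinates that appear in some defining form, and by $y$ the other
coordinates. Let $\fg$ be the space of diagonal vector fields
$X=\sum\chi_i(X)\,x_i\,\partial/\partial x_i$ annihilated by the defining
forms. The lift of $\cD$ is spanned by $\fg$ and the
$\partial/\partial y_j$. The \emph{weights} $\chi_i$ span $\fg^*$.
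We give the monomial $x^\nu$ the weight $\sum\nu_i\chi_i$.

\begin{prop}\label{p:maps}
  An endomorphism $f$ of degree $d\ge2$ preserves $\cD$ if and only if
  \begin{equation*}
    f[x:y]=[P_0(x):\dots:P_m(x):R(x,y)],
  \end{equation*}
  and there is a linear automorphism $\sigma$ of $\fg^*$, permuting the set
  of weights, such that every monomial of $P_i$ has weight
  $d\,\sigma(\chi_i)$.
\end{prop}

The condition is sufficient. Indeed, if $\tau:\fg\to\fg$ is defined by
$\chi\circ\tau=d\,\sigma(\chi)$, then $DP\cdot X=(\tau X)\circ P$ for
$X\in\fg$. Necessity is proved in Section~\ref{sec:proof}.
Note that $\sigma$ has finite order, so it becomes the identity when $f$ is
replaced by a suitable iterate.

\subsection{Linear projections}
If all weights are equal, the leaves are the fibers of $[x:y]\mapsto[x]$,
and there is no condition on the monomials of $P$.

This case is always present: \emph{if $f$ preserves a distribution of rank
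$0<q<k$, then an iterate of $f$ preserves a linear projection
$\P^k\dashrightarrow\P^r$ with $0<r<k$.}
To see this, apply Theorem~A and Proposition~\ref{p:maps}, and assume that
$\sigma$ is the identity. If there is a variable $y_j$, project to $[x]$.
Otherwise $\dim\fg=q+1\ge2$, so the real convex hull of the weights has two
distinct vertices $\chi$ and $\chi'$. A monomial of degree $d$ and weight
$d\chi$ involves only variables of weight $\chi$, and likewise for $\chi'$.
If a third weight occurs, project to the variables of weight $\chi$ or
$\chi'$. If not, one of these two groups contains at least two variables,
and we project to that group.

\subsection{Codimension one}
Suppose $\cD$ is defined by the single form
$\sum_{i=0}^m\lambda_i\,dx_i/x_i$, with all $\lambda_i\ne0$, and that
$\sigma$ is the identity. A monomial $x^\nu$ may appear in $P_i$ exactly
when the exponent of $x^\nu/x_i^d$ is a multiple of $\lambda$.
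There are three cases.
\begin{itemize}
\item[(i)]
  If $m=1$, the leaves form a pencil of hyperplanes.
\item[(ii)]
  Suppose $m\ge2$ and, up to order and scale,
  $\lambda=(-e,e_1,\dots,e_m)$ with coprime positive integers $e_i$.
  The leaves form the pencil spanned by $x_0^e$ and
  $w=x_1^{e_1}\cdots x_m^{e_m}$. Here $P_i=c_ix_i^d$ for $i\ge1$, and $P_0$
  is a combination of the monomials $x_0^{d-je}w^j$.
\item[(iii)]
  For all other $\lambda$, we have $P_i=c_ix_i^d$ for every $i$.
\end{itemize}
When $k=2$, these are the cases found in~\cite{DJ1,FP1}.

\subsection{Two skew lines}\label{sec:skew}
The lines in $\P^3$ meeting both $\{x_0=x_1=0\}$ and $\{x_2=x_3=0\}$ are the
leaves of a toric foliation. It is preserved by
$f=[\Theta(x_0,x_1):\Theta(x_2,x_3)]$, where $\Theta$ lifts any selfmap
$\theta$ of $\P^1$ of degree $d$. The map
\begin{equation*}
  \pi=[x_0x_2:x_0x_3+x_1x_2:x_1x_3]
\end{equation*}
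semiconjugates $f$ to the symmetric square of $\theta$, an endomorphism of
$\P^2$. The indeterminacy set of $\pi$ consists of the two skew lines, and
every line meets the support of the Green current of $f$. Thus the
disjointness hypothesis of~\cite[Theorem~1.1]{DT} can fail.

\section{Proofs of Theorems~A and~B}\label{sec:proof}
Call a space of linear forms $A\subset V^*$ \emph{invariant} if
$F^*A\subset\Sym^dA$, and \emph{periodic} if it is invariant under an
iterate. If $A$ is invariant, $F$ descends to a selfmap $F_A$ of
$V_A=V/A^\perp$. We have $F_A^{-1}(0)=\{0\}$, since $F^{-1}(A^\perp)$ has
the same dimension as $A^\perp$. If $A$ is periodic, we write $F_A^n$ for the
map induced by $F^n$, where $n$ is a multiple of the period. Let $\ft_A$ be
the set of $X\in\End V_A$ such that
\begin{equation}\label{e:torus}
  DF_A^n\cdot X=d^n\,X\circ F_A^n
\end{equation}
for some such $n\ge1$.

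The argument rests on three lemmas, which we prove at the end of the
section. The first one deals with a single distribution.

\begin{lem}\label{l:single}
  If $\cD$ is periodic, there are a periodic space $A$ and a subspace
  $\fg\subset\ft_A$ such that the lift of $\cD$ is the preimage, under
  $V\to V_A$, of the distribution spanned by $\fg$.
\end{lem}

The other two allow us to treat all distributions at once.

\begin{lem}\label{l:torus}
  For periodic $A$, the set $\ft_A$ is the Lie algebra of an algebraic
  torus $T_A\subset GL(V_A)$. If $A\subset A'$ are periodic, then $T_{A'}$
  preserves $A$ and acts on it through $T_A$.
\end{lem}

\begin{lem}\label{l:lattice}
  Under sum and intersection, the periodic subspaces of $V^*$ form a finite
  distributive lattice $\cA$.
\end{lem}

\begin{proof}[Proof of Theorem~A]
  For $A\in\cA$, let $A^-$ be the sum of the members of $\cA$ strictly
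  contained in $A$. By Lemma~\ref{l:torus}, $A^-$ is stable under $T_A$.
  Choose a $T_A$-stable complement $C_A$ of $A^-$ in $A$, and a basis of
  $C_A$ consisting of eigenvectors of $T_A$.

  Induction on $\dim A$ gives $A=\sum_{B\subset A}C_B$.
  The spaces $C_A$ are independent. Indeed, list the members of $\cA$ in
  order of nondecreasing dimension. If $B$ runs over the members listed
  before $A$, distributivity gives
  \begin{equation*}
    A\cap\sum B=\sum(A\cap B)\subset A^-,
  \end{equation*}
  so $C_A$ meets $\sum C_B$ trivially. The chosen bases therefore combine
  into a basis $z_0,\dots,z_k$ of $V^*$. Each $A\in\cA$ is spanned by some
  of the $z_i$, and these are eigenvectors of $T_A$ by
  Lemma~\ref{l:torus}.

  Now let $\cD$ be periodic, and take $A$ and $\fg$ from
  Lemma~\ref{l:single}. At a general point, the lift of $\cD$ is spanned by
  the fields $z_j\,\partial/\partial z_j$ with $z_j\notin A$, and by $\fg$,
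  which consists of diagonal fields in the remaining variables.
  Its annihilator is thus spanned by forms $\sum\lambda_i\,dz_i/z_i$ with
  constant coefficients. We have $\sum\lambda_i=0$, since the lift contains
  the radial direction.
\end{proof}

\begin{proof}[Proof of Theorem~B]
  The distribution $\ker D\pi$ is periodic, hence toric. On the torus
  $T=\{z_0\cdots z_k\ne0\}\subset\P^k$, its leaves are the cosets of a
  connected complex Lie subgroup $H$. An open piece of a general coset lies
  in a fiber of $\pi$ of the same dimension. So $H$ has the same dimension
  as its Zariski closure, and is a subtorus. The extension
  $\pi^*\C(Y)\subset\C(T/H)$ is then algebraic. It is trivial, because
  irreducibility of the general fiber means that $\pi^*\C(Y)$ is
  algebraically closed in $\C(\P^k)$. The field $\C(T/H)$ is generated by
  the characters of the torus $T/H$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:single} and Proposition~\ref{p:maps}]
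  We may assume that $\cD$ is invariant and has rank less than $k$.
  By Proposition~\ref{p:free}, $M$ has a basis formed by a basis of a space
  $K\subset V$ of constant fields and by linear fields $X_1,\dots,X_b$.

  Let $X\in M$. By invariance, $DF\cdot X$ is a combination of elements of
  $K$ and of the $X_j\circ F$, with rational coefficients. The quotient of
  $S\otimes V$ by the submodule that these generate is the base change of
  $Q$ by $F$. It is torsion free, as $Q$ is torsion free and $F$ is flat.
  Hence
  \begin{equation}\label{e:push}
    DF\cdot X\equiv\sum_{j=1}^b s_j\,(X_j\circ F)\pmod{S\otimes K},
    \qquad s_j\in S.
  \end{equation}

  First take $X\in K$. The entries of $DF\cdot X$ are polynomials of degree
  $d-1$, whereas those of $X_j\circ F$ have degree $d$. Therefore
  $DF\cdot X\in S\otimes K$. This says that $A=K^\perp$ is invariant.
  In particular $F(K)\subset K$, and so $F(K)=K$.

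  Next let $\fg\subset\Hom(V,V_A)$ be spanned by the $X_j$ modulo $K$.
  For linear $X$ we may take the $s_j$ in~\eqref{e:push} to be constants.
  We get a linear map $\tau:\fg\to\fg$ with
  \begin{equation}\label{e:tau}
    DF_A(\bar z)\,X(z)=(\tau X)(F(z)),\qquad X\in\fg,\ z\in V,
  \end{equation}
  where $\bar z$ is the class of $z$ in $V_A$. As $DF_A$ is generically
  invertible, $\tau$ is injective, hence bijective. For $z\in K$ the left
  side of~\eqref{e:tau} vanishes, because $d\ge2$. Since $F(K)=K$, every
  element of $\fg$ vanishes on $K$. Thus $\fg\subset\End V_A$, and
  \begin{equation*}
    DF_A^n\cdot X=(\tau^nX)\circ F_A^n\qquad\text{for all $n\ge1$.}
  \end{equation*}

  Lemma~\ref{l:diag}, applied to a high iterate, shows that $\fg$ is
  diagonalizable. Let $z\in V_A\setminus\{0\}$ be an eigenvector of weight
  $\chi\in\fg^*$. Euler's identity gives
  \begin{equation*}
    (\tau X)(F_A(z))=\chi(X)\,DF_A(z)z=d\,\chi(X)F_A(z).
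  \end{equation*}
  As $F_A(z)\ne0$, the functional $d\,\chi\circ\tau^{-1}$ is again a weight.
  So the automorphism $\sigma(\chi)=d^{-1}\chi\circ\tau$ permutes the
  finite set of weights. The weights span $\fg^*$, so $\sigma^n$ is the
  identity for some $n$. Then $\tau^n=d^n$, that is, $\fg\subset\ft_A$.
  This proves the lemma.

  In the setting of Proposition~\ref{p:maps}, the space $K$ is spanned by
  the $\partial/\partial y_j$. The space $\fg$ defined there is contained in
  the one defined here, and both have dimension $q+1-\dim K$, so they agree.
  Invariance of $A$ says that $F=(P(x),R(x,y))$. Equation~\eqref{e:tau}
  says that the monomials of $P_i$ have weight
  $\chi_i\circ\tau=d\,\sigma(\chi_i)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:torus}]
  If~\eqref{e:torus} holds for $n$, it holds for all multiples of $n$.
  So $\ft_A$ is a vector space, and one arbitrarily large $n$ works for all
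  its elements. By Lemma~\ref{l:diag}, $\ft_A$ is diagonal in some basis.
  For diagonal $X$, condition~\eqref{e:torus} is a system of linear
  equations with integer coefficients, one for each monomial occurring in a
  component of $F_A^n$. Thus $T_A=\exp\ft_A$ is an algebraic torus, and
  \begin{equation*}
    F_A^n(tz)=t^{d^n}F_A^n(z),\qquad t\in T_A.
  \end{equation*}

  Now let $A\subset A'$, choose $n$ that works for both, and put
  $\Phi=F_{A'}^n$. The kernel $L$ of $V_{A'}\to V_A$ satisfies
  $\Phi^{-1}(L)=L$. If $t\in T_{A'}$ has order dividing $d^{nj}$, then
  $\Phi^j(tL)=\Phi^j(L)\subset L$, so $tL=L$. As $j$ varies, these $t$ are
  Zariski dense in $T_{A'}$. Hence $T_{A'}$ preserves $L$ and its
  annihilator $A$. Equation~\eqref{e:torus} passes from $V_{A'}$ to the
  quotient $V_A$, so the induced action is through $T_A$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:lattice}]
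  The set $\cA$ is closed under sums. It is closed under intersections
  since $\Sym A\cap\Sym B=\Sym(A\cap B)$. So it is a modular lattice of
  finite length. A distributive lattice of finite length is finite, and we
  only need to prove distributivity.

  If it fails, Birkhoff's criterion~\cite{Bi} provides three distinct
  members $A_1,A_2,A_3$ whose pairwise intersections all equal one space
  $B$, and whose pairwise sums all equal one space $E$. Choose $n$ such that
  these spaces are invariant under $F^n$. Then $F_E^n$ restricts to a
  selfmap $\Phi$ of the zero set $W\ne\{0\}$ of $B$ in $V_E$, and
  $\Phi^{-1}(0)=\{0\}$.

  We have $W^*=A_1/B\oplus A_2/B$, and $A_3/B$ is the graph of an
  isomorphism between the summands. Choose bases $u_i$ of $A_1/B$ and $v_i$
  of $A_2/B$ such that the $u_i+v_i$ form a basis of $A_3/B$.
  Invariance gives
  \begin{equation*}
    \Phi(u,v)=(\Phi_1(u),\Phi_2(v))
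    \quad\text{and}\quad
    \Phi_1(u)+\Phi_2(v)=\Phi_3(u+v).
  \end{equation*}
  Setting $u=0$ or $v=0$ shows that $\Phi_1=\Phi_2=\Phi_3$. Setting $u=v$
  then gives $2\Phi_1=2^{d^n}\Phi_1$. So $\Phi=0$, a contradiction.
\end{proof}

\section{The local case}\label{sec:local}
It remains to prove Theorem~C. We shall continue $\cD$ along almost every
line, and show by an area estimate that the continuation is rational.

The singular set of $\cD$ has $\mu$-measure zero. By analytic continuation
we may therefore shrink $U$ to a ball that meets $J$ and is relatively
compact in the chart $\{z_0=1\}\subset V$, with $\cD$ having a holomorphic
frame $v_1,\dots,v_q$ near $\overline U$. Fix a ball $U'\Subset U$ with
$\kappa=\mu(U')>0$, and put $\varepsilon=\kappa/10$.

Let $\Gr$ be the Grassmannian of $q$-dimensional linear subspaces of $\P^k$.
A $q$-dimensional subspace of a tangent space determines a point of $\Gr$.
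For $n\ge0$ and $y\in U$, let $\gamma_n(y)\in\Gr$ be the point determined by
$Df^n(\cD_y)$, and write $\gamma=\gamma_0$. The meromorphic map $\gamma_n$
is given in Pl\"ucker coordinates by
\begin{equation*}
  s_n=F^n\wedge(DF^n\cdot v_1)\wedge\dots\wedge(DF^n\cdot v_q).
\end{equation*}
Let $\omega$ and $\omega_{\Gr}$ be the Fubini--Study forms on $\P^k$ and
$\Gr$. For a general line $\ell$, set
\begin{equation*}
  a_n(\ell)=d^{-kn}\int_{U'\cap f^{-n}(\ell)}\gamma_n^*\omega_{\Gr}.
\end{equation*}

\begin{lem}\label{l:area}
  For almost every line $\ell$, we have $\liminf a_n(\ell)<\infty$.
\end{lem}
\begin{proof}
  The plurisubharmonic functions $u_n=d^{-n}\log\|s_n\|$ are uniformly
  bounded above on $U$, by Cauchy's estimates. Up to a fixed constant,
  \begin{equation*}
    \|s_n\|=\|F^n\|^{q+1}\,
    \|Df^n(v_1)\wedge\dots\wedge Df^n(v_q)\|_\omega.
  \end{equation*}
  Since the Lyapunov exponents are positive, $u_n(y)$ is bounded below for
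  $\mu$-almost every $y\in U$. Hence $(u_n)$ is bounded in
  $L^1_{\mathrm{loc}}(U)$. By Crofton's formula,
  \begin{equation*}
    \int a_n(\ell)\,d\ell
    \le\int_{U'}dd^cu_n\wedge\bigl(d^{-n}(f^n)^*\omega\bigr)^{k-1}.
  \end{equation*}
  The forms $d^{-n}(f^n)^*\omega$ have uniformly bounded potentials on $U$.
  So the right side is bounded, by the Chern--Levine--Nirenberg inequality.
  Fatou's lemma finishes the proof.
\end{proof}

By~(a) in Section~\ref{sec:selfmaps}, there is an $\varepsilon$-good ball
$B\subset U$ centered at a point of $J$. If $g:B\to U$ is an inverse branch
of $f^n$, the hypothesis of Theorem~C applies at the image of the center.
By analytic continuation,
\begin{equation}\label{e:branch}
  \gamma_n\circ g=\gamma\quad\text{on $B$.}
\end{equation}

\begin{lem}\label{l:line}
  For almost every line $\ell$ meeting $B$, the restriction of $\gamma$ to
  $\ell\cap B$ extends to a holomorphic map $\ell\to\Gr$.
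\end{lem}
\begin{proof}
  We may assume that almost every point of $\ell$ is typical and that
  $\liminf a_n(\ell)<\infty$. Take $Z\subset\ell$ as in~(b), and fix a small
  closed disc $\Delta_0\subset(\ell\cap B)\setminus Z$.

  Let $\Delta\subset\ell\setminus Z$ be a compact topological disc
  containing $\Delta_0$. Both $B$ and $\Delta$ are $\varepsilon$-good.
  Compare their branches at a typical interior point of $\Delta_0$.
  We see that at least $(1-2\varepsilon)d^{kn}$ of the branches on $\Delta$
  agree on $\Delta_0$ with one of the branches on $B$. Call these branches
  \emph{matched}. If $g$ is matched, $g(\Delta)$ meets $U'$ and $n$ is
  large, then the images of $g$ and of its partner on $B$ lie in $U$, as
  both have small diameter. By~\eqref{e:branch}, $\gamma_n\circ g$ is then a
  meromorphic, hence holomorphic, continuation of $\gamma|_{\Delta_0}$ to
  the interior of $\Delta$.

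  Let $x$ be a typical interior point of $\Delta$. For large $n$, at least
  $(\kappa-\varepsilon)d^{kn}$ points of $f^{-n}(x)$ lie in $U'$.
  Distinct branches take distinct values at $x$, so all but
  $2\varepsilon d^{kn}$ of these points have the form $g(x)$ with $g$
  matched. In particular the continuation exists; denote it by
  $\gamma_\Delta$.

  If $x$ is also interior to a second such disc $\Delta'$, then, as
  $\kappa>5\varepsilon$, some $y\in U'\cap f^{-n}(x)$ lies on a matched
  branch for each of the two discs. Thus
  $\gamma_\Delta(x)=\gamma_n(y)=\gamma_{\Delta'}(x)$.
  Typical points are dense in $\ell$, and the interiors of the discs cover
  $\ell\setminus Z$. So the continuations glue to a holomorphic map
  $\gamma:\ell\setminus Z\to\Gr$.

  We have also shown that, for typical $x\in\ell\setminus Z$ and large $n$,
  at least $\frac\kappa2d^{kn}$ inverse branches $g$ satisfy $g(x)\in U'$
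  and $\gamma_n\circ g=\gamma$ near $x$ in $\ell$. Write $a_n(\ell)$ as the
  integral over $\ell$ of a sum over inverse branches. Fatou's lemma gives
  \begin{equation*}
    \frac\kappa2\int_{\ell\setminus Z}\gamma^*\omega_{\Gr}
    \le\liminf a_n(\ell)<\infty.
  \end{equation*}
  A holomorphic map of finite area from a punctured disc to a projective
  variety extends over the puncture. Hence $\gamma$ extends to $\ell$.
\end{proof}

We can now show that $\gamma$ is rational. Pick $p\in B$ such that
Lemma~\ref{l:line} holds for almost every line through $p$. Let $\varphi$
be a coordinate of $\gamma$ in an affine chart around $\gamma(p)$, and write
\begin{equation*}
  \varphi(p+tv)=\sum_{j\ge0}\varphi_j(v)\,t^j,
\end{equation*}
where the $\varphi_j$ are polynomials on $\C^k$. By Kronecker's criterion,
a power series over a field is rational if and only if its Hankel matrix
has finite rank. So there is an integer $r$ such that
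$(\varphi_{i+j}(v))_{i,j\ge0}$ has rank at most $r$ on a set of $v$ of
positive measure. The minors of order $r+1$ then vanish identically.
The same criterion over $\C(v)$ shows that $\varphi(p+tv)$ is rational in
$(t,v)$. Hence $\varphi$ is rational.

Thus $\cD$ extends to a distribution on $\P^k$. As $\mu$ is mixing,
$U\cap J\cap f^{-n}(U)$ is nonempty for all large $n$. For these $n$, the
identity $(f^n)^*\cD=\cD$ holds on an open set, and hence on $\P^k$.
Two consecutive values of $n$ give $f^*\cD=\cD$. By Theorem~A, $\cD$ is
toric. This completes the proof of Theorem~C.

\begin{thebibliography}{LPRT}

\bibitem[Bi]{Bi}
G.~Birkhoff.
\emph{Lattice theory}. Third edition, Amer. Math. Soc., 1967.

\bibitem[BD1]{BD1}
J.-Y.~Briend and J.~Duval.
\emph{Exposants de Liapounoff et distribution des points p\'eriodiques d'un
endomorphisme de $\C\P^k$}.
Acta Math. \textbf{182} (1999), 143--157.

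\bibitem[BD2]{BD2}
J.-Y.~Briend and J.~Duval.
\emph{Deux caract\'erisations de la mesure d'\'equilibre d'un endomorphisme
de $\P^k(\C)$}.
Publ. Math. IH\'ES \textbf{93} (2001), 145--159.

\bibitem[BH]{BH}
W.~Bruns and J.~Herzog.
\emph{Cohen--Macaulay rings}. Cambridge University Press, 1993.

\bibitem[DJ1]{DJ1}
M.~Dabija and M.~Jonsson.
\emph{Endomorphisms of the plane preserving a pencil of curves}.
arXiv:math/0703050.

\bibitem[DJ2]{DJ2}
M.~Dabija and M.~Jonsson.
\emph{Algebraic webs invariant under endomorphisms}.
arXiv:0907.3895.

\bibitem[DS]{DS}
T.-C.~Dinh and N.~Sibony.
\emph{Dynamics in several complex variables: endomorphisms of projective
spaces and polynomial-like mappings}.
arXiv:0810.0811.

\bibitem[DFG]{DFG}
R.~Dujardin, C.~Favre and T.~Gauthier.
\emph{When do two rational functions have locally biholomorphic Julia sets?}
Trans. Amer. Math. Soc. \textbf{376} (2023).

\bibitem[DT]{DT}
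C.~Dupont and J.~Taflin.
\emph{Dynamics of fibered endomorphisms of $\P^k$}.
arXiv:1811.06909.

\bibitem[FP1]{FP1}
C.~Favre and J.~V.~Pereira.
\emph{Foliations invariant by rational maps}.
Math. Z. \textbf{268} (2011), 753--770.

\bibitem[FP2]{FP2}
C.~Favre and J.~V.~Pereira.
\emph{Webs invariant by rational maps on surfaces}.
arXiv:1410.3133.

\bibitem[Gr]{Gr}
P.~Griffiths.
\emph{Variations on a theorem of Abel}.
Invent. Math. \textbf{35} (1976), 321--390.

\bibitem[HR]{HR}
M.~Hochster and J.~L.~Roberts.
\emph{The purity of the Frobenius and local cohomology}.
Adv. Math. \textbf{21} (1976), 117--172.

\bibitem[Hu]{Hu}
J.~E.~Humphreys.
\emph{Introduction to Lie algebras and representation theory}.
Springer, 1972.

\bibitem[JX]{JX}
Z.~Ji and J.~Xie.
\emph{Local rigidity of Julia sets}. Preprint, 2023.

\bibitem[KT]{KT}
T.~Kawakami and B.~Totaro.
\emph{Endomorphisms of varieties and Bott vanishing}.
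J. Algebraic Geom. \textbf{34} (2025).

\bibitem[LPRT]{LPRT}
F.~Lo Bianco, J.~V.~Pereira, E.~Rousseau and F.~Touzet.
\emph{Rational endomorphisms of codimension one holomorphic foliations}.
arXiv:2007.12541.

\bibitem[LM]{LM}
Y.~Luo and S.~Meng.
\emph{Totally invariant subvarieties of $\P^n$}.
arXiv:2610.10103.

\bibitem[MY]{MY}
Y.~Matsuzawa and S.~Yoshikawa.
\emph{Totally invariant subsets of endomorphisms of projective space}.
arXiv:2611.36041.

\bibitem[Ta]{Ta}
V.~Tapiero.
\emph{Invariant foliations for endomorphisms of $\P^2$ with a
pluripotentialist product structure}.
arXiv:2403.17023.

\end{thebibliography}

\end{document}
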